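\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Near-Optimal Anisotropic Triangulations\\ are Computable in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a function of two variables, we consider the problem of finding the smallest triangulation on which it can be approximated to a prescribed accuracy, with no restriction on the shape of the triangles.
Anisotropic Voronoi diagrams address this problem asymptotically, for smooth functions.
For general data it is NP-hard, and polynomial-time algorithms have, since 1994, lost an essentially logarithmic factor in the number of triangles.
We show that a constant factor suffices: in polynomial time, one can find a continuous piecewise-linear function on $O(N)$ triangles that fits given samples at least as well as the best one on $N$ triangles.
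Up to an arbitrarily small additive error, the same holds for Lipschitz functions, with the error measured over the whole domain.
These results follow from a structural property of \emph{all} planar triangulations: each is refined by a binary hierarchy of linear size whose cells have bounded complexity.
A constant-factor approximation for the smallest polygon separating two point sets also follows.
\end{abstract}

\section{Introduction}

The accuracy of a piecewise-linear approximation depends on the shape of its triangles as much as on their number.
Near a ridge, or wherever a function bends more in one direction than in another, a few long triangles can replace very many round ones.
It is therefore natural to leave the triangulation completely free, and to ask for the best one of a given size.

One line of work derives the triangulation from a metric.
The Hessian of the function defines a distance, and a well-spaced set of sites is connected according to its anisotropic Voronoi diagram~\cite{LS,DW}.
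Canas and Gortler~\cite{CG}, whose stated motivation is optimal function approximation, prove that the dual of an orphan-free planar diagram, in the sense of~\cite{DW}, is always an embedded triangulation.
Meshes adapted to the Hessian are known to be asymptotically optimal under suitable conditions~\cite{Clarkson,Mirebeau}.
These guarantees concern a fixed smooth function as the number of triangles tends to infinity.
They say nothing about a given budget of triangles, about creases, or about measured data.

A second line of work compares the output with the optimum for the instance at hand.
Agarwal and Suri~\cite{AS} show that it is NP-hard to find the smallest piecewise-linear function that fits a set of samples within a tolerance.
They give a polynomial-time algorithm that returns $O(N\log N)$ triangles when $N$ suffice.
Mitchell~\cite{Mit93} obtains a logarithmic factor for the related problem of separating two point sets by a polygon with few vertices.
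Constant factors are known for convex surfaces~\cite{BG} and, for general samples, in quasi-polynomial time~\cite{BBV}.
To our knowledge, it has remained open whether a constant factor can be achieved in polynomial time.

The obstacle is structural.
Dynamic programming can optimize over recursive partitions, but an optimal triangulation need not be recursive, and making it so creates additional pieces.
If the recursion splits cells along straight lines, then $n$ disjoint segments can always be separated with $O(n\log n/\log\log n)$ cells, and this many are sometimes necessary~\cite{PY,Toth03,Toth11}.
Straight cuts therefore cannot refine a general triangulation at constant cost.

In this paper, we show that the loss disappears if cuts are allowed to bend twice.
Every triangulation with $N$ triangles is refined by a binary hierarchy with $O(N)$ leaves, all of whose cells have bounded complexity (Cor.~\ref{cor:tri}).
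The best such hierarchy can be found in polynomial time.
This gives a constant-factor approximation for the problem of Agarwal and Suri (Thm.~\ref{th:samples}), and for polygonal separation (Cor.~\ref{cor:separation}).
It also gives near-best approximations of an arbitrary Lipschitz function, in the maximum and $L^p$ norms (Thm.~\ref{th:lipschitz}).

Several ingredients come from earlier work.
Dynamic programming over polygons of bounded complexity is used in~\cite{AHW}.
Cuts that follow horizontal ``fences'' attached to the boundary of a cell, joined by a vertical segment, are the basis of the constant-factor algorithms for independent sets of rectangles of Mitchell~\cite{Mit21} and G\'alvez et al.~\cite{Galvez}.
They were extended to polygons with a bounded number of edge directions in~\cite{GHMT}.
In our construction the fences are the input segments themselves, which may have arbitrary directions, and a segment becomes a fence as soon as it is crossed.
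The balancing step is a variant of Chazelle's polygon-cutting argument~\cite{Chazelle}, and the use of lines through pairs of samples follows~\cite{AS}.

\section{Setup}\label{sec:setup}

A \emph{triangulation} is a finite set of non-degenerate triangles in the plane that meet face to face.
Let $\mathcal{S}_N$ be the set of continuous functions that are affine on each triangle of some triangulation with at most $N$ triangles.
We consider two kinds of data.

\medskip\noindent{\bf Samples.}
We are given a finite set $P\subset\mathbb{Q}^2$ and values $z_u\in\mathbb{Q}$, $u\in P$.
The error of a function $g$, whose domain must contain $P$, is the $\ell^p$ norm of the vector $(g(u)-z_u)_{u\in P}$.

\medskip\noindent{\bf Lipschitz functions.}
We are given a Lipschitz function $f$ on $\Omega=[0,1]^2$.
By rescaling, we assume that $f$ is $1$-Lipschitz and $f(0,0)=0$, so that $|f|\le 2$.
We assume that its values at rational points are rational and computable in polynomial time, as they are for a polyhedral terrain with rational vertices.
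The error of a function $g$ with domain $\Omega$ is $\|f-g\|_{L^p(\Omega)}$.

\medskip
In either case, $\sigma_N$ denotes the infimum of the error over $g\in\mathcal{S}_N$.

\medskip\noindent{\bf Hierarchies.}
We identify a non-vertical line with the affine function of which it is the graph.
Given lines $\ell,\ell'$ with $\ell\le\ell'$ on $[a,b]$, the corresponding \emph{trapezoid} is
\[ [\ell,\ell';a,b)=\{(x,y): a\le x<b,\ \ \ell(x)\le y<\ell'(x)\}. \]
Trapezoids are half-open so that they can partition a set exactly.
A point $(x,y)$ belongs to a trapezoid if and only if $(x+\tau^2,y+\tau)$ is in its interior for all small $\tau>0$.
It is therefore enough to check identities between unions of trapezoids away from their boundaries.
Throughout, $B$ is a half-open, axis-parallel box.

\begin{definition}
A \emph{block} is a disjoint union of at most $81$ trapezoids.
A \emph{hierarchy} is a binary tree of blocks whose root is $B$, in which every internal node is the disjoint union of its two children, and every leaf is a trapezoid.
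Its \emph{size} is its number of leaves.
It is \emph{over} $(\mathcal{L},X)$ if all the trapezoids that make up its blocks have their lines in $\mathcal{L}$ and their abscissae $a,b$ in $X$.
\end{definition}

Empty nodes can be pruned without increasing the size, and we do so without comment.
The reason for bounding the complexity of the blocks is the following.

\begin{lemma}\label{lem:search}
Let $\mathcal{L}$ and $X$ be finite sets of rational lines and abscissae over which $B$ is a trapezoid.
Let every trapezoid over $(\mathcal{L},X)$ have a given non-negative rational cost, and let the cost of a hierarchy be the sum (or the maximum) of the costs of its leaves.
A hierarchy over $(\mathcal{L},X)$ of least cost among those of size at most $m$ can be found in time polynomial in $m$ and in the size of the input.
\end{lemma}
\begin{proof}
There are polynomially many blocks.
Equality and disjointness of blocks can be tested on the open faces of the arrangement formed by $\mathcal{L}$ and the vertical lines at $X$.
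For a non-empty block $C$, let $E(C,j)$ be the least cost of a tree of blocks with root $C$ and at most $j$ leaves.
Then $E(C,j)$ is the least of the following values: the cost of $C$, if $C$ is a trapezoid; and the sum (or maximum) of $E(C_1,j_1)$ and $E(C_2,j_2)$, over all partitions of $C$ into non-empty blocks $C_1,C_2$ and all $j_1,j_2\ge1$ with $j_1+j_2=j$.
These values can be tabulated in order of increasing $j$.
\end{proof}

\noindent{\bf Families of segments.}
Let $S$ be a family of $n$ closed, non-vertical segments in the interior of $B$.
We say that $S$ is \emph{non-crossing} if their relative interiors are disjoint.
It is \emph{separated} if the segments are disjoint and their $2n$ endpoints have distinct abscissae.
A segment $s$ has supporting line $\ell_s$, spans an interval $[a_s,b_s]$, and is \emph{active} on $[a_s,b_s)$.
The top and bottom of $B$ are treated as two additional segments, not counted in $n$.

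An \emph{$S$-trapezoid} is a trapezoid $[\ell_s,\ell_t;a,b)$ such that $s$ and $t$ are active on all of $[a,b)$, and $a,b$ are abscissae of endpoints.
It is \emph{elementary} if its interior meets no segment.
An \emph{$S$-hierarchy} is a hierarchy whose blocks are made of $S$-trapezoids, and whose leaves are elementary.

\section{Summary of Results and Outline}

There are two main results.
The first is that \emph{every non-crossing family of $n$ segments has an $S$-hierarchy of size at most $68n+9$} (Thm.~\ref{th:hierarchy}).
The second is that \emph{an error of $\sigma_N$ can be achieved with $O(N)$ triangles in polynomial time}: exactly for samples (Thm.~\ref{th:samples}), and up to any additive error for Lipschitz functions (Thm.~\ref{th:lipschitz}).

We begin with separated segments, for which the hierarchy can be built from simple polygons (Sec.~\ref{sec:separated}).
We then show that a hierarchy depends only on the vertical order of the segments, and so survives any deformation that preserves this order (Sec.~\ref{sec:general}).
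This removes the assumption of separation, and later allows us to round an unknown optimal triangulation onto a polynomial set of lines.
The algorithms are obtained in Sec.~\ref{sec:final}.
Note that they never run the construction of Sec.~\ref{sec:separated}.
Its only role is to show that the search of Lem.~\ref{lem:search} has a good solution to find.

\section{Hierarchies of Linear Size (Part I: separated segments)}\label{sec:separated}

In this section $S$ is separated.
We split the closure of $B$ recursively into closed simple polygons, called \emph{cells}.

The \emph{pieces} of a cell $C$ are the closures of the components of $s\cap\operatorname{int}C$, for $s\in S$.
A piece is \emph{floating} if it is a whole segment of $S$ contained in $\operatorname{int}C$.
It is \emph{anchored} if one of its ends (its \emph{root}) is on $\partial C$, the rest of it is in $\operatorname{int}C$, and its other end (its \emph{tip}) is an endpoint of $S$.
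We will see that there are no other pieces.
The \emph{free region} $U$ of $C$ is $\operatorname{int}C$ with the anchored pieces removed.
Floating pieces are not removed.
Since $U$ is an open disk with disjoint slits made from its boundary, it is simply connected.

A \emph{bridge} is the closure of a maximal open vertical segment in $U$.
Each end of a bridge has a \emph{foot} on $\partial C$: the end itself, if it lies on $\partial C$, and otherwise the root of the anchored piece that contains it.

\begin{definition}
The \emph{cut} defined by a bridge is the union of the bridge with the portions of anchored pieces that join its ends to their feet.
\end{definition}

A cut is a path with at most three links, and it crosses only floating pieces.
Once crossed, a floating piece is anchored in every cell that contains part of it, and so no segment is crossed twice.

We only use bridges of two kinds.
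A \emph{wall} is a bridge with an end at a corner of $C$, at a root, or at a tip.
The other kind is a bridge through an endpoint of a floating piece.
The \emph{earlier bridges} of a cell are those used to split its ancestors, together with the two vertical sides of $B$.

\begin{lemma}\label{lem:invariants}
If only these two kinds of bridges are used, then every cut splits its cell into two simple polygons, and every cell $C$ has the following properties.
\begin{itemize}
\item[(i)] Every non-vertical side of $C$ lies in a segment of $S$, or in the top or bottom of $B$.
\item[(ii)] Every piece is floating or anchored, and distinct pieces are disjoint.
\item[(iii)] Every corner and every root lies on an earlier bridge.
\item[(iv)] If a vertical line contains earlier bridges, then their union is a single segment, disjoint from $\operatorname{int}C$.
This segment is a side of $B$ or contains an endpoint of $S$.
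\end{itemize}
\end{lemma}
\begin{proof} See Appendix A. \end{proof}

Cuts can increase the number of sides of a cell.
Suppose that $C$ has $k$ sides, and that the feet of a cut divide $\partial C$ into two arcs with $k_1$ and $k_2$ straight links.
Then
\begin{equation}\label{eq:sides}
k\le k_1+k_2\le k+2, \qquad\text{and the two new cells have at most } k_1+3 \text{ and } k_2+3 \text{ sides.}
\end{equation}
The key lemma shows that the number of sides can always be brought back down, regardless of how many anchored pieces are in the way.

\begin{lemma}\label{lem:balance}
A cell with $k>4$ sides has a wall whose cut produces two cells with at most $3k/4+6$ sides each.
\end{lemma}
\begin{proof}
We first show that each vertical line $\lambda$ contains at most two walls.
If $\lambda$ contains a tip then, by (iv) and the fact that endpoints have distinct abscissae, it contains no earlier bridge.
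By (iii), the tip is then the only corner, root or tip on $\lambda$, and we let $\beta$ be this point.
Otherwise, let $\beta$ be the union of the earlier bridges on $\lambda$.
In both cases $\beta$ is connected, is disjoint from $U$, and contains every corner, root and tip on $\lambda$.
A wall on $\lambda$ must therefore start at the top or at the bottom of $\beta$.

The walls form the vertical decomposition of $U$.
They divide it into open trapezoids (possibly triangles), which we call faces.
The top of a face lies in a single side of $C$ or in a single anchored piece, and so does its bottom.
Each vertical side of a face consists of at most two walls and a connected part of the set $\beta$ of its line.
Hence a face is bounded by at most four walls and, apart from isolated points, its closure meets $\partial C$ in at most four segments.
Since $U$ is simply connected, every wall disconnects it, and the adjacency graph of the faces is a tree.
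This tree has an edge, since otherwise $k\le4$.

Call an arc of $\partial C$ \emph{short} if it has fewer than $(k-4)/4$ links.
If some wall determines no short arc then, by~\eqref{eq:sides}, both of its arcs have at most $k+2-(k-4)/4=3k/4+3$ links, and the claim follows.

Assume instead that every wall determines a short arc.
By~\eqref{eq:sides}, it determines only one.
Orient each edge of the tree away from the side on which the short arc lies.
A finite oriented tree has a sink, that is, a face $F$ such that the arc beyond each of its walls is short.
Now $\partial C$ is covered by these short arcs, of which there are at most four, and by the closure of $F$.
Each link of these arcs, and each of the at most four segments in which the closure of $F$ meets $\partial C$, lies in a single side of $C$.
Therefore $k<4\cdot(k-4)/4+4=k$, a contradiction.
\end{proof}

\begin{theorem}\label{th:separated}
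A separated family of $n$ segments has an $S$-hierarchy of size at most $68n+9$.
\end{theorem}
\begin{proof}
Starting from the closure of $B$, treat each cell $C$, with $k$ sides, as follows.
\begin{enumerate}
\item If no endpoint of $S$ lies in $\operatorname{int}C$, stop. By (ii), $C$ has no pieces.
\item Otherwise, if $k\ge37$, use the cut of Lem.~\ref{lem:balance}.
\item Otherwise, choose an endpoint $u\in\operatorname{int}C$.
If $u$ is a tip, cut using the wall that goes up from $u$.
If $u$ is on a floating piece, cut using the bridge through $u$.
\end{enumerate}
By~\eqref{eq:sides}, a cut of type~3 produces cells with at most $(36+1)+3=40$ sides each, and at most $44$ sides in total.
At most one of the two therefore has $37$ or more sides.
A cut of type~2, applied to a cell with at most $40$ sides, produces cells with at most $3\cdot40/4+6=36$ sides.
By induction, every cell has at most $40$ sides.
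Moreover, each cut of type~2 immediately follows a cut of type~3, and no two follow the same one.

A cut of type~3 passes through the chosen endpoint, which is then interior to no later cell.
There are thus at most $2n$ cuts of type~3, and at most $4n$ cuts in all.
Each cut adds at most $8$ to the total number of sides.
The process therefore ends with at most $4n+1$ cells, which have at most $32n+4$ sides in total.

Finally, draw in each cell the vertical chords that leave its corners, ignoring its pieces.
There are at most two per corner, so a cell with $k$ sides is divided into at most $2k+1\le81$ trapezoids.
By (i), (iii) and (iv), their half-open versions are $S$-trapezoids, and so every cell becomes a block.
The trapezoids of a final cell are elementary, and we complete the tree by splitting them off one at a time.
The number of leaves is at most $2(32n+4)+(4n+1)=68n+9$.
\end{proof}

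\section{Hierarchies of Linear Size (Part II: triangulations)}\label{sec:general}

The edges of a triangulation share endpoints, and so are not separated.
Instead of repeating the construction with degenerate polygons, we deform its result.

Let $S$ be separated, and let $A$ be the set of abscissae of its endpoints and of the sides of $B$.
A \emph{deformation} of $S$ consists of a non-decreasing map $\varphi:A\to\mathbb{R}$ and a new non-vertical line $\ell'_s$ for each segment $s$.
The segment $s$ becomes active on $[\varphi(a_s),\varphi(b_s))$, which may be empty.
We require that $\varphi$ fix the abscissae of the sides of $B$, that the top and bottom of $B$ keep their lines, and that
\begin{equation}\label{eq:order}
\text{if $s$ is below $t$ on some vertical line, then } \ell'_s\le\ell'_t \text{ wherever both are now active.}
\end{equation}

\begin{lemma}\label{lem:deform}
Given an $S$-hierarchy and a deformation, replace every trapezoid $[\ell_s,\ell_t;a,b)$ by $[\ell'_s,\ell'_t;\varphi(a),\varphi(b))$.
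The result is a hierarchy, and the interiors of its leaves meet no deformed segment.
\end{lemma}
\begin{proof}
Fix an abscissa $x'$ in the range of $B$, and let $x$ be the largest element of $A$ with $\varphi(x)\le x'$.
For all $a,b\in A$,
\[ \varphi(a)\le x'<\varphi(b) \iff a\le x<b. \]
The segments active at $x'$ after the deformation are therefore those that were active at $x$ before it.
By~\eqref{eq:order}, their vertical order is weakly preserved.

Before the deformation, these segments divide the section of $B$ at $x$ into non-empty half-open gaps.
Afterwards, they divide the section at $x'$ into corresponding gaps, some of which may be empty.
A trapezoid covers a gap at $x$ exactly when its replacement is assigned the corresponding gap at $x'$.
All the identities that define a hierarchy therefore carry over, one vertical line at a time.
An elementary trapezoid covers at most one gap on each vertical line, and so does its replacement.
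\end{proof}

\begin{theorem}\label{th:hierarchy}
Every non-crossing family $S$ of $n$ segments has an $S$-hierarchy of size at most $68n+9$.
\end{theorem}
\begin{proof}
Shorten every segment at both ends by small, generic amounts, to obtain a separated family $S^\circ$.
Keep the same lines, and let $\varphi$ send each new abscissa to the one it came from.
If the amounts are small enough, then $\varphi$ is non-decreasing.
Condition~\eqref{eq:order} holds because the segments of $S$ do not cross.
Apply Lem.~\ref{lem:deform} to the hierarchy that Thm.~\ref{th:separated} gives for $S^\circ$.
\end{proof}

Taking $S$ to be the edges of a triangulation, of which there are at most three per triangle, we obtain:

\begin{corollary}\label{cor:tri}
Given a triangulation with $N$ triangles and no vertical edges in the interior of $B$, there is a hierarchy of size at most $204N+9$ each of whose leaves lies in a single triangle or is disjoint from the interiors of all of them.
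\end{corollary}

\section{Final Results}\label{sec:final}

To apply Lem.~\ref{lem:search}, we need polynomially many lines and abscissae that are rich enough to describe a near-optimal solution.
We must also turn the discontinuous approximation carried by the leaves into a continuous one.
The lemmas of this section are proved in Appendices B and C.

\medskip\noindent{\bf Samples.}
Here the candidate lines are derived from the samples themselves.

\begin{lemma}\label{lem:canonical}
Given $P$, one can compute in polynomial time a box $B$ and sets $\mathcal{L},X$ with the following property.
For every triangulation $T$ with $N$ triangles, there is a hierarchy over $(\mathcal{L},X)$, of size at most $4760N+9$, such that whenever a leaf contains a sample covered by $T$, all of its samples lie in a single triangle of $T$.
\end{lemma}

\begin{lemma}\label{lem:shrink}
Given $m$ disjoint rational trapezoids, one can compute in polynomial time, for each one that contains samples, a closed convex polygon with at most $8$ sides and non-empty interior that contains exactly the same samples, in such a way that these polygons are disjoint.
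\end{lemma}

\begin{theorem}\label{th:samples}
There is an absolute constant $c$ such that, for $p\in\{1,2,\infty\}$, given samples and an integer $N\ge1$, one can compute a function in $\mathcal{S}_{cN}$ with error at most $\sigma_N$, in time polynomial in $N$ and in the size of the input.
\end{theorem}
\begin{proof}
Let the cost of a trapezoid be the least error with which an affine function fits the samples in it (squared, if $p=2$).
This is computed exactly by linear programming or by least squares.
Costs are added if $p<\infty$, and combined by taking the maximum if $p=\infty$.
Apply Lem.~\ref{lem:search} to the sets of Lem.~\ref{lem:canonical}, with $m=4760N+9$.

Let $g\in\mathcal{S}_N$ be any competitor, with triangulation $T$.
In the hierarchy that Lem.~\ref{lem:canonical} gives for $T$, the function $g$ agrees with a single affine function on the samples of each leaf.
The affine functions fitted to the leaves of the computed hierarchy therefore have, together, error at most that of $g$.
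Since $g$ is arbitrary, their error is at most $\sigma_N$.

Replace the leaves by the polygons of Lem.~\ref{lem:shrink}.
Triangulate the convex hull of these polygons, using their corners as vertices and including their sides as edges.
This takes $O(m)$ triangles.
Each vertex belongs to exactly one polygon, and we give it the value of the affine function of that polygon.
The resulting continuous function agrees with the fitted function on every polygon, and hence at every sample.
\end{proof}

Any samples can be interpolated with $O(|P|)$ triangles.
We can therefore try $N=1,2,\dots$ until a given tolerance is met, which proves the following.

\begin{corollary}\label{cor:AS}
The smallest piecewise-linear function that fits given samples within a tolerance $\epsilon$ can be approximated to within a constant factor in size, with the same tolerance, in polynomial time.
\end{corollary}

The same search applies to polygonal separation.
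The passage from disjoint convex polygons to a single polygon, given in Appendix B, follows~\cite{Mit93}.

\begin{corollary}\label{cor:separation}
Given disjoint finite sets of red and blue rational points, one can compute in polynomial time a simple polygon that contains all the red points and no blue point, and whose number of vertices is within a constant factor of the minimum.
\end{corollary}

\noindent{\bf Lipschitz functions.}
A small error on a dense set of samples does not control the error between them, since the optimal triangles may be arbitrarily thin.
We therefore round the triangulation itself.
Let $\Omega_\zeta=[\zeta,1-\zeta]^2$, and call the coordinates $(x+ty,y)$ a \emph{shear} of the plane.

\begin{lemma}\label{lem:round}
Given $N$ and a rational $0<\zeta<1/4$, one can compute, in time polynomial in $N/\zeta$, a list of $3N+1$ shears, and a box $B$ and sets $\mathcal{L},X$ in sheared coordinates, with the following property.
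For every triangulation $T$ of $\Omega$ with at most $N$ triangles there is, in one of the shears, a hierarchy over $(\mathcal{L},X)$ of size at most $204N+9$, each of whose leaves is either disjoint from $\Omega_\zeta$ or contained in the $\zeta$-neighborhood of a single triangle of $T$.
\end{lemma}

Fix $p\in\{1,2,3,\dots\}\cup\{\infty\}$.
An affine function is \emph{$H$-bounded} if its gradient, and its values on $\Omega$, are at most $H$ in norm.

\begin{lemma}\label{lem:tame}
For $0<\eta<1$ there is $H$, polynomial in $N/\eta$, with the following property.
If $g\in\mathcal{S}_N$ has error $e\le2$, then there are $H$-bounded affine functions $h_\Delta$, one for each triangle $\Delta$ of $g$, that together have error at most $e+\eta$.
\end{lemma}

\begin{lemma}\label{lem:continuous}
Let $\Omega_\zeta$ be tiled by $m$ rational convex polygons, each with at most $8$ corners and each carrying an $H$-bounded rational affine function.
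Let $e$ be their joint error on $\Omega_\zeta$.
For any $\eta>0$, one can compute a continuous piecewise-linear function on $O(m)$ triangles with error at most $e+\eta$ on $\Omega_\zeta$, in time polynomial in $H$, $1/\eta$ and the size of the input.
\end{lemma}

\begin{theorem}\label{th:lipschitz}
There is an absolute constant $c$ such that, for each fixed $p$, given a $1$-Lipschitz function $f$, an integer $N\ge2$ and $0<\eta<1$, one can compute $g\in\mathcal{S}_{cN}$ with
\[ \|f-g\|_{L^p(\Omega)}\le\sigma_N+\eta, \]
in time polynomial in $N/\eta$.
\end{theorem}
\begin{proof}
We obtain an error of $\sigma_N+7\eta$, which is enough.
We may assume that $1/\eta$ is an integer.
Take $H$ from Lem.~\ref{lem:tame}, and let $\mathcal{H}$ be the set of $(H+1)$-bounded affine functions whose three coefficients are multiples of $\eta/3$.
This set has polynomial size.
Choose $\zeta\le\eta/100$, with $1/\zeta$ a polynomially bounded integer, such that $(H+2)\zeta\le\eta$ and, if $p<\infty$, $(8N\zeta)^{1/p}(H+3)\le\eta$.
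Let $m=204N+9$.

For each shear of Lem.~\ref{lem:round}, let the cost of a trapezoid $\tau$ be the minimum, over $h\in\mathcal{H}$, of $\int_{\tau\cap\Omega_\zeta}|f-h|^p$.
If $p=\infty$, use $\sup_{\tau\cap\Omega_\zeta}|f-h|$ instead.
The cost is zero if $\tau\cap\Omega_\zeta$ has no interior.
The functions involved have polynomially bounded Lipschitz constants.
By evaluating them on a fine triangulation of $\tau\cap\Omega_\zeta$, we can compute each integral to within $\eta^p/m$, and each supremum to within $\eta$, in polynomial time.
Apply Lem.~\ref{lem:search} with these approximate costs, and keep the best result over all shears.

Consider a competitor in $\mathcal{S}_N$ with error $e$.
We may assume that $e\le2$, since the zero function achieves this.
By Lem.~\ref{lem:tame}, and after rounding coefficients, its triangles $\Delta$ carry functions $h_\Delta\in\mathcal{H}$ with joint error at most $e+2\eta$.
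Take the hierarchy of Lem.~\ref{lem:round}, and give each leaf that meets $\Omega_\zeta$ the function of a triangle in whose $\zeta$-neighborhood it lies.
If $p=\infty$, this increases the error by at most $(H+2)\zeta\le\eta$.
If $p<\infty$, note that the leaves are disjoint, that the $\zeta$-neighborhood of a triangle exceeds it in area by at most $8\zeta$, and that $|f-h_\Delta|\le H+3$ on $\Omega$.
The error therefore increases by at most $(8N\zeta)^{1/p}(H+3)\le\eta$.

One of the hierarchies searched thus has error at most $e+3\eta$ on $\Omega_\zeta$.
Allowing for the inexact costs, the one that we compute has error at most $e+5\eta$, and hence at most $\sigma_N+5\eta$.
Clip its leaves to $\Omega_\zeta$, discard those with no interior, and apply Lem.~\ref{lem:continuous}.
This gives a continuous $g_0$, on $O(N)$ triangles, with error at most $\sigma_N+6\eta\le8$ on $\Omega_\zeta$.

Finally, let $D$ be the homothety that maps $\Omega$ onto $\Omega_\zeta$, and $g=g_0\circ D$.
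Since $D$ moves points by at most $2\zeta$,
\[ \|f-g\|_{L^p(\Omega)}\le 2\zeta+(1-2\zeta)^{-2/p}(\sigma_N+6\eta)\le\sigma_N+6\eta+42\zeta\le\sigma_N+7\eta. \qedhere \]
\end{proof}

In mesh generation, the vertices are usually required to lie on the graph of $f$.
The interpolant of $f$ on the triangulation of $g$ differs from $g$ by at most $\|f-g\|_\infty$, and so:

\begin{corollary}
For $p=\infty$, one can compute in time polynomial in $N/\eta$ a triangulation of $\Omega$ with $O(N)$ triangles on which the interpolant of $f$ has error at most $2\sigma_N+\eta$.
\end{corollary}

\section{Conclusion and Open Questions}

We have shown that, up to a constant factor in size, free triangulations of the plane are no more expressive than hierarchical partitions with cells of bounded complexity.
As a result, near-optimal anisotropic approximations can be computed in polynomial time for every instance and every budget, without smoothness of the data and without reference to a metric.

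The results are theoretical.
The constants are large, and the exponent in Lem.~\ref{lem:search} is far too large for an implementation.
Neither has been optimized.
It would be useful to know whether a near-linear running time is possible, and whether the constant $c$ can be brought arbitrarily close to one.
For a polyhedral terrain, the time in Thm.~\ref{th:lipschitz} is polynomial in the Lipschitz constant divided by the accuracy, and not in the logarithm of this ratio.

We do not claim that our triangulations are duals of anisotropic Voronoi diagrams.
If every triangulation had a refinement of linear size that is dual to an orphan-free diagram, then the duals studied in~\cite{CG} would themselves be near-optimal for every instance.
We do not know whether this is so.

Finally, the argument is planar.
Lemma~\ref{lem:balance} relies on the fact that the vertical decomposition of a slit disk is a tree, and we have no substitute for it in three dimensions, or on surfaces that are not graphs of functions.

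\section*{Appendix A: Cuts}

\begin{proof}[Proof of Lemma~\ref{lem:invariants}]
The properties hold for the closure of $B$.
Assume that they hold for $C$, and consider a cut of $C$.

The two ends of the bridge are distinct points on a vertical line.
If they had the same foot, they would lie on the same anchored piece, which is impossible because pieces are not vertical.
The feet are therefore distinct.
Anchored pieces are disjoint from each other and from the interior of the bridge.
Hence the cut is a simple path that meets $\partial C$ only at its two ends, and it splits $C$ into two simple polygons.

(i) The non-vertical links of the cut lie in segments of $S$.
Since the segments are disjoint, a non-vertical side cannot pass from one segment to another.

(ii) A floating piece meets the cut in at most one point, which is interior to the bridge.
If this point is interior to the piece, we obtain one anchored piece in each new cell.
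If it is an endpoint, the piece becomes anchored in one of the two cells.
If an anchored piece contains an end of the bridge, then its portion between the root and that end becomes part of the boundary.
What remains of it, if anything, is anchored at that end.
Every other piece lies in one of the new cells and keeps its type.
Each segment of $S$ thus contributes at most one piece to each cell, and so pieces are disjoint.

(iii) New roots lie on the new bridge.
A new corner is an end of the new bridge, or a root of $C$.

(iv) Let $\lambda$ be the line of the new bridge.
Suppose first that the bridge contains an endpoint $u$ of $S$ with $u\in\operatorname{int}C$.
This covers bridges through an endpoint of a floating piece, and walls that end at a tip.
The point $u$ is the only endpoint on $\lambda$, so by (iv) any union of earlier bridges on $\lambda$ would contain it.
That union is disjoint from $\operatorname{int}C$, and so there are no earlier bridges on $\lambda$.
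In the remaining case, the new bridge is a wall that ends at a corner or a root.
By (iii) it touches an earlier bridge on $\lambda$, and the union remains a single segment.
In both cases, the new bridge is disjoint from the interiors of the new cells.
\end{proof}

\section*{Appendix B: Samples}

\begin{proof}[Proof of Lemma~\ref{lem:canonical}]
Let $\mathcal{K}$ consist of the samples, the segments that join two samples, and all non-empty bounded intersections of at most six closed half-planes, each bounded by a line through two samples.
This family can be listed in polynomial time.
Choose a rational $\gamma>0$ smaller than half the least $\ell^\infty$ distance between two disjoint members of $\mathcal{K}$, and write $K^\gamma=K+[-\gamma,\gamma]^2$.
Each $K^\gamma$ is a convex polygon with at most $10$ sides.
It contains the same samples as $K$, and contains them in its interior.
Disjoint members of $\mathcal{K}$ remain disjoint after this enlargement.
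Let $B$ contain all the $K^\gamma$ in its interior.
Let $\mathcal{L}$ consist of the lines of the non-vertical sides of $B$ and of all the $K^\gamma$, and let $X$ consist of the abscissae of their corners.

Now let $T$ be given.
The relative interiors of its triangles, edges and vertices are disjoint, and there are at most $7N$ of them.
For each one that contains a non-empty set $Q$ of samples, choose a closed simplex $\Delta$ inside it that contains $Q$.
We claim that some $K\in\mathcal{K}$ satisfies $Q\subseteq K\subseteq\Delta$.

If $Q$ is collinear, take its convex hull.
Otherwise $\Delta$ is a triangle.
For each side of $\Delta$, choose a vertex of the convex hull of $Q$ that is extreme in the outward normal direction of that side.
Let $K$ be the intersection of the half-planes that support the hull along the two edges at each of these vertices.
There are at most six, and $K\supseteq Q$.
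The two half-planes at a chosen vertex intersect in a cone that lies on the inner side of the corresponding side of $\Delta$.
Hence $K\subseteq\Delta$, as claimed.

We obtain at most $7N$ disjoint polygons $K^\gamma$.
Their interiors cover the samples covered by $T$, and the samples of each one lie in a single triangle of $T$.
Let $S$ be the family of their non-vertical sides.
It is non-crossing and has at most $70N$ members, so Thm.~\ref{th:hierarchy} gives an $S$-hierarchy over $(\mathcal{L},X)$ of size at most $4760N+9$.

Suppose that a leaf contains a sample in the interior of one of these polygons $K^\gamma$.
Then the interiors of the leaf and of $K^\gamma$ have a common point, which we may take at a generic abscissa.
The first segments above and below this point are sides of $K^\gamma$.
Since the leaf is an elementary $S$-trapezoid, they are its top and bottom.
By convexity, the leaf is contained in $K^\gamma$, and so all its samples lie in one triangle of $T$.
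\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
Replace $[\ell,\ell';a,b)$ by its subset
\[ \{(x,y): a\le x\le b-\gamma,\ \ \ell(x)\le y\le\ell'(x)-\gamma\}, \]
where $\gamma>0$ is small enough that no sample is lost.
These sets are compact, convex and disjoint, and have at most four sides.
Add to each a small square, chosen so that they remain disjoint and gain no sample.
Both parameters can be computed from the positive gaps involved, and have polynomial bit size.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:separation}]
Assume that there is at least one red point, and let $P$ be the set of all the points.
Give a trapezoid cost one if it contains both colors, and zero otherwise.
An optimal polygon with $k$ vertices has a triangulation with $k-2$ triangles, which covers exactly the red points.
By Lem.~\ref{lem:canonical}, there is a hierarchy of size $O(k)$ and cost zero.
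We find one by applying Lem.~\ref{lem:search} with $m=1,2,\dots$

Applying Lem.~\ref{lem:shrink} to the leaves that contain red points, we obtain $O(k)$ disjoint convex polygons that cover the red points and contain no blue point.
Perturb their corners slightly so that no segment between two corners passes through a blue point.
Triangulate their convex hull as in Thm.~\ref{th:samples}, and choose edges of this triangulation that connect the polygons in a spanning tree.
The union of the polygons and these edges is compact and contractible, and contains no blue point.
Its Minkowski sum with a sufficiently small square is a simple polygon with $O(k)$ vertices that separates the two colors.
\end{proof}

\section*{Appendix C: Lipschitz functions}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $n=3N$ and $M=2n$, and use the shears with $t\in\{0,1/n,\dots,1\}$.
An edge with direction $(u,v)$, $v\ne0$, has slope $1/(t+u/v)$ after the shear.
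This is infinite, or exceeds $M$ in absolute value, for at most one of the $n+1$ values of $t$.
Horizontal edges remain horizontal.
Since $T$ has at most $n$ edges, there is a shear in which all its slopes are at most $M$ in absolute value.
We work in these coordinates, in which $\Omega\subseteq[0,2]\times[0,1]$, and take $B=[-1,3)\times[-1,2)$.
Undoing the shear multiplies distances by at most two.

Choose $\xi$, with $1/\xi$ a polynomially bounded integer, such that $\theta=(2M+8)\xi$ satisfies $4n\theta<\zeta$.
Let $X$ consist of the multiples of $\xi$ in $[-1,3]$.
Let $\mathcal{L}$ consist of the lines whose slope and intercept are multiples of $\xi$ of absolute value at most $2M+3$.

Let $S$ be the edges of $T$, and $S^\circ$ the shortened family used in the proof of Thm.~\ref{th:hierarchy}.
Among disjoint non-vertical segments, the relation ``$s$ is below $t$ on some vertical line'' is acyclic~\cite{GY}.
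We can therefore number the segments of $S^\circ$ by distinct ranks $r(s)\in\{1,\dots,n\}$ that increase upwards.
Deform $S^\circ$ as follows.
Let $\varphi$ send each abscissa to the original abscissa in $S$, rounded down to a multiple of $\xi$.
Let $\ell'_s$ be the line $\ell_s+r(s)\theta$, with its slope and intercept rounded to multiples of $\xi$.
This rounding changes the line by at most $4\xi$ over $[-1,3]$.

To check~\eqref{eq:order}, let $s$ be below $t$, with both active at $x'$ after the deformation.
Then $x'$ is within $\xi$ of the common interval of the two original edges, on which $\ell_s\le\ell_t$.
Hence
\[ \ell'_t(x')-\ell'_s(x')\ge\theta-2M\xi-8\xi=0. \]
The deformed segments also stay strictly between the bottom and the top of $B$.
Thm.~\ref{th:separated} and Lem.~\ref{lem:deform} now give a hierarchy over $(\mathcal{L},X)$ of size at most $68n+9=204N+9$.

Each of its non-empty leaves is obtained from a leaf $[\ell_s,\ell_t;a,b)$, with $a<b$, of the $S$-hierarchy of Thm.~\ref{th:hierarchy}.
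The closure of that leaf lies in one triangle of $T$, or outside the interior of $\Omega$.
Every point of the new leaf is within $\xi$ horizontally, and $n\theta+4\xi+M\xi$ vertically, of this closure.
Its distance from it is thus at most $2n\theta$, and less than $\zeta$ in the original coordinates.
The new leaf therefore lies in the $\zeta$-neighborhood of a triangle, or is disjoint from $\Omega_\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Let $w=(\eta/2)^p/N$ if $p<\infty$, and $w=\eta$ if $p=\infty$.
Note that $\|g\|_{L^p(\Omega)}\le4$.

If the smallest altitude of $\Delta$ is at least $w$, let $h_\Delta$ be the affine function that agrees with $g$ on $\Delta$.
The maximum of $|g|$ on $\Delta$ is at most an absolute constant times its mean, and $\Delta$ has area at least $w^2/2$.
The maximum is therefore $O(w^{-2})$.
Since $\Delta$ has width at least $w$ in every direction, $h_\Delta$ is $O(w^{-3})$-bounded.

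The remaining triangles are thin, and have total area at most $Nw$.
If $p<\infty$, give them the zero function.
This increases the error by at most $2(Nw)^{1/p}=\eta$.

Let $p=\infty$.
If the longest side of a thin triangle has length at most $w$, use the constant value of $f$ at one of its vertices, which has error at most $w$.
Otherwise, let $h_\Delta$ agree with $g$ on the longest side and be constant in the perpendicular direction.
Its gradient is at most $8/w$, so it is $O(w^{-1})$-bounded.
Every point of $\Delta$ projects onto the longest side and is within $w$ of its projection.
The error on $\Delta$ is therefore at most $e+w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:continuous}]
Regard the tiling as a plane graph whose vertices are all the corners.
It has $O(m)$ vertices and edges.
Let $h_F$ be the function of the face $F$.
If the difference between the functions of two adjacent faces changes sign along their common edge, insert a vertex at its zero.
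For each edge $E$, let $h_E$ be the function of one of its faces.
For each vertex $u$, let $z_u$ be the value at $u$ of the function of one of its faces.

Fix a small $\rho>0$.
Shrink each face $F$ homothetically towards an interior point $c_F$, so that each vertex $u$ on its boundary moves to a point $u_F\ne u$ within distance $\rho$.
On each edge $E=uv$, mark points $u_E$ and $v_E$ within $\rho$ of $u$ and $v$ respectively, so that $u,u_E,v_E,v$ are distinct and in this order.
For each face $F$, and each edge $E=uv$ of $F$, form the five triangles
\[ c_Fu_Fv_F,\qquad u\,u_Eu_F,\qquad v\,v_Ev_F,\qquad u_Ev_Ev_F,\qquad u_Ev_Fu_F. \]
The last four tile the trapezoid $u\,v\,v_Fu_F$.
Together, these $O(m)$ triangles form a triangulation of $\Omega_\zeta$.
Define $g$ by giving the points $c_F$, $u_F$, $u_E$ and $u$ the values $h_F(c_F)$, $h_F(u)$, $h_E(u)$ and $z_u$, respectively.

Suppose that $p=\infty$.
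Move every $u_F$ and $u_E$ back to $u$, keeping its value.
Each point $(x,g(x))$ of the graph moves to a point $(x',g(x))$ with $|x-x'|\le\rho$.
The first triangle lands on the graph of $h_F$ over $F$.
The second and third land on vertical segments over a vertex, between values of functions of its faces.
The last two land in the region between the graphs of $h_E$ and $h_F$ over $E$, which is convex because $h_E-h_F$ does not change sign on $E$.
In all cases, $g(x)$ lies between the values at $x'$ of the functions of two faces that contain $x'$.
Hence $|f(x')-g(x)|\le e$, and $|f(x)-g(x)|\le e+\rho$.

Suppose that $p<\infty$.
On each shrunken face, $|g-h_F|\le H\rho$.
The rest of the square has area $O(m\rho)$, and there $|f-g|\le H+2$.
The error is therefore at most $e+H\rho+(H+2)\cdot O\big((m\rho)^{1/p}\big)$.

In both cases, a value of $\rho$ polynomially small in $\eta/(m(H+2))$ gives an error of at most $e+\eta$.
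\end{proof}

\end{document}
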